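\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\pr}{pr}

\title{Continuity and discontinuity of the solutions of degenerate complex Monge-Amp\`ere equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study complex Monge-Amp\`ere equations whose reference form is smooth, semipositive and big. The solution is bounded under an integral condition on the density which is optimal for radial densities. It is continuous at a point of the non-K\"ahler locus as soon as its restriction to this locus is, hence everywhere on surfaces. In every dimension $n\ge5$ we construct a projective example with smooth positive density whose solution is discontinuous. Thus the global continuity problem has a negative answer.
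\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a compact connected K\"ahler manifold of dimension $n$ and let $\Omega>0$ be a smooth volume form. Yau's proof of the Calabi conjecture \cite{Yau} gives a smooth solution of
\begin{equation}\label{MA}
(\omega+dd^c\varphi)^n=f\,\Omega,\qquad \sup_X\varphi=0,
\end{equation}
when $\omega$ is a K\"ahler form and $f>0$ is smooth with $\int_Xf\,\Omega=\int_X\omega^n$. Using the theory of Bedford and Taylor \cite{BT}, Ko{\l}odziej \cite{Kol} obtained continuous solutions for much rougher densities. Birational geometry leads to forms $\omega$ which are not positive definite, and this case was treated in \cite{EGZ1} and \cite{DP}.

From now on $\omega\ge0$ is a smooth closed $(1,1)$-form which is \emph{big}, that is $\int_X\omega^n>0$, and $f\ge0$ satisfies $\int_Xf\,\Omega=\int_X\omega^n$. We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$. We denote by $\cP_\omega$ the set of $\omega$-plurisubharmonic ($\omega$-psh) functions, by $\chi$ the class of $\omega$ and by $\Sigma$ its non-K\"ahler locus, called $\Sigma_\chi$ in \cite{DP}. Our starting point is \cite[Theorem 1.2 (A)]{DP}.

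\begin{theorem}[Demailly-Pali]\label{DPthm}
If $f\in L\log^{n+\eps}L$ for some $\eps>0$, then \eqref{MA} has a bounded solution $\varphi\in\cP_\omega$, which is continuous on $X\smallsetminus\Sigma$. The current $\omega+dd^c\varphi$ is the only solution in the Bedford-Taylor class $\mathrm{BT}_\chi$ of \cite{DP}.
\end{theorem}

Two questions remain: how far the hypothesis on $f$ can be weakened, and what happens on $\Sigma$. For the first, the standard sufficient condition is Ko{\l}odziej's (see \cite{GL}, \cite{DZZ}). In the scale $L\log^nL\,(\log\log L)^r$ it requires $r>n$. For the second, global continuity is known when $\omega$ is the pull-back of a K\"ahler form under a resolution of a normal space \cite{DZ}, \cite{CGZ}, \cite{GGZ}, \cite{CC}. The general case has been open, see the Appendix.

We set $m_f(s):=\int_{\{f>e^s\}}f\,\Omega$ and consider the condition
\begin{equation}\label{I}
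\int_0^{\infty}m_f(s)^{1/n}\,ds<+\infty .
\end{equation}

\begin{theorem}\label{main}
{\bf (A)} The conclusions of Theorem \ref{DPthm} hold under \eqref{I}, in particular if $f\in L\log^nL\,(\log\log L)^r$ with $r>n-1$. Conversely, suppose that $f\,\Omega$ has a radial nonincreasing density on a coordinate ball and that $f$ is bounded outside this ball. Then \eqref{I} is necessary for the existence of a bounded solution.

\smallskip\noindent
{\bf (B)} Under \eqref{I}, the solution $\varphi$ is continuous at $x_0\in\Sigma$ if and only if $\varphi|_\Sigma$ is continuous at $x_0$. In particular its points of discontinuity form a meagre subset of $\Sigma$.

\smallskip\noindent
{\bf (C)} Under \eqref{I}, the solution is continuous on $X$ if $\dim\Sigma\le1$. This is always the case when $n\le2$.
\end{theorem}

One would like to remove the restriction on $\Sigma$ in (C). Our main result shows that this is impossible, even for the best densities.

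\begin{theorem}\label{counter}
For every $n\ge5$ there exist a projective manifold $X$ of dimension $n$ and a smooth closed big form $\omega\ge0$, with integral cohomology class, having the following properties.

\smallskip\noindent
{\bf (A)} For some smooth density $f>0$, the bounded solution of \eqref{MA} is not continuous.

\smallskip\noindent
{\bf (B)} Some bounded $\omega$-psh function is not a pointwise limit of continuous $\omega$-psh functions.

\smallskip\noindent
{\bf (C)} The $\omega$-psh envelope of some smooth function is not continuous.
\end{theorem}

In particular the question of global H\"older continuity, as stated in \cite[Section 3.2]{DGZ}, has a negative answer. We do not decide the continuity problem in dimensions $3$ and $4$.

The mechanism is the following. We build $X$ in such a way that every bounded $\omega$-psh function induces a function $u$ on $\PP^1\times\PP^1$ with
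\[
u(s,t+1)\le u(s,t)+\frac1{1+|s|^2},\qquad u(t,0)\le u(s,t).
\]
These inequalities give $u(2^mj,0)\le u(j,0)+4/j$ for all $m$. Only a continuous $u$ has to satisfy the same bound at the limit point $(\infty,0)$. Indeed the inequalities allow a function with very thin wells of fixed depth at the points $(j,0)$, which jumps at $(\infty,0)$. Section \ref{sglue} turns such constraints into a manifold and a form, and Section \ref{sex} constructs the wells.

\section{$L^\infty$-estimates under an optimal condition}

In this section we normalize $\int_X\omega^n=1$ and write $\mu=f\,\Omega$. For a Borel set $E$ we put $\Vol(E)=\int_E\Omega$ and
\[
\Capa(E)=\sup\Big\{\int_E(\omega+dd^cw)^n\ :\ w\in\cP_\omega,\ -1\le w\le0\Big\}.
\]
By \cite{BEGZ}, equation \eqref{MA} has a unique solution among the $\omega$-psh functions of full Monge-Amp\`ere mass, and the comparison principle holds for such functions. By \cite[Lemmas 2.4 and 2.9]{DP} there are $C,\alpha>0$ such that
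\begin{equation}\label{cap}
\Vol(E)\le Ce^{-\alpha/\Capa(E)^{1/n}},\qquad \Capa(\{\varphi<-s\})\le C/s
\end{equation}
for all $E$, all $s>0$ and all $\varphi\in\cP_\omega$ with $\sup_X\varphi=0$.

\begin{lemma}\label{stab}
Let $m$ be a nonincreasing function with $\int_0^\infty m^{1/n}<+\infty$. Let $\mathcal S$ be the set of solutions of \eqref{MA} whose density satisfies $m_f\le m$.

\smallskip\noindent
{\bf (A)} The set $\mathcal S$ is uniformly bounded.

\smallskip\noindent
{\bf (B)} For every $\eta\in(0,1)$ there is $\delta>0$ with the following property. If $\varphi\in\mathcal S$, $v\in\cP_\omega$, $v\le1$ and $\int_X(v-\varphi)_+\,\Omega\le\delta$, then $v\le\varphi+\eta$.
\end{lemma}

\begin{proof}
For every $s\ge0$ we have
\begin{equation}\label{split}
\mu(E)\le m(s)+e^s\Vol(E).
\end{equation}
Taking $s=\alpha x/2$ and using \eqref{cap}, we see that $\Capa(E)^{1/n}\le1/x$ implies
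\[
\mu(E)^{1/n}\le F(x):=\big(m(\alpha x/2)+Ce^{-\alpha x/2}\big)^{1/n}.
\]
The function $F$ is nonincreasing and integrable.

Let $v\in\cP_\omega$ with $-B\le v\le1$. Set $U_s=\{\varphi<v-s\}$ and $a(s)=\Capa(U_s)^{1/n}$. For $0<t\le B+2$ and $w\in\cP_\omega$ with $-1\le w\le0$, the $\omega$-psh function $v-s+\frac t{B+2}(w-B-v)$ lies between $v-s-t$ and $v-s$. Comparing it with $\varphi$ gives
\begin{equation}\label{iter}
t\,a(s+t)\le(B+2)\,\mu(U_s)^{1/n}.
\end{equation}
Put $t_k=(B+2)2^{k+1}F(2^k)\le4(B+2)\int_{2^{k-1}}^{2^k}F$. Then $t_k\le B+2$ for all $k\ge k_0$, with $k_0$ depending only on $F$. For these $k$, \eqref{iter} shows that $a(s)\le2^{-k}$ implies $a(s+t_k)\le2^{-k-1}$. Iterating, we obtain
\begin{equation}\label{concl}
a(s)\le2^{-k}\quad\Longrightarrow\quad v\le\varphi+s+4(B+2)\int_{2^{k-1}}^\infty F .
\end{equation}
The inequality holds first almost everywhere by \eqref{cap}, hence everywhere.

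Statement (A) follows from \eqref{concl} with $v=0$ and from \eqref{cap}. For (B), let $B$ be a bound for $\mathcal S$ and replace $v$ by $\max(v,-B)$. Choose $k$ so that the last term of \eqref{concl} is at most $\eta/3$. We have $\Vol(U_{\eta/3})\le3\delta/\eta$. Hence \eqref{split} and \eqref{iter} give $a(2\eta/3)\le2^{-k}$ when $\delta$ is small, and \eqref{concl} applies.
\end{proof}

\begin{corollary}\label{conv}
If uniformly bounded densities $f_i$ converge to $f$ in $L^1$, then the corresponding solutions of \eqref{MA} converge uniformly.
\end{corollary}

\begin{proof}
Every subsequence of solutions has an $L^1$-convergent subsequence, which is uniformly Cauchy by Lemma \ref{stab} (B). Its limit solves \eqref{MA} for $f$ by \cite{BT}, and this solution is unique.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (A)]
Boundedness follows from Lemma \ref{stab}. Once a bounded solution exists, it is unique in $\mathrm{BT}_\chi$ by \cite[Theorem 4.2 (A)]{DP}. Continuity outside $\Sigma$ is proved in the next section.

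If $f\in L\log^nL\,(\log\log L)^r$, then $\int_e^\infty s^{n-1}(\log s)^rm_f(s)\,ds<+\infty$ by Fubini's theorem. This is enough when $n=1$. For $n\ge2$ and $r>n-1$, H\"older's inequality gives
\[
\int_e^\infty m_f^{1/n}ds\le\Big(\int_e^\infty s^{n-1}(\log s)^rm_f\,ds\Big)^{\frac1n}\Big(\int_e^\infty\frac{ds}{s(\log s)^{r/(n-1)}}\Big)^{\frac{n-1}n}<+\infty .
\]

For the converse, denote by $B_r$ the concentric balls, $B_1$ being the given one. A bounded solution yields a bounded psh function $v\le0$ on $B_1$ with $(dd^cv)^n=\mu$. Let $\mu_k$ be obtained by truncating the radial density at height $k$. The function
\[
u_k(z)=-2\int_{|z|}^1\mu_k(B_r)^{1/n}\,\frac{dr}r
\]
is psh, vanishes on $\partial B_1$ and satisfies $(dd^cu_k)^n=\mu_k\le\mu$. So $v\le u_k$ by the comparison principle, whence $\int_0^1\mu(B_r)^{1/n}dr/r<+\infty$. For large $s$, monotonicity and Chebyshev's inequality show that $\{f>e^s\}\subset B_r$ with $r=Ce^{-s/2n}$. This gives \eqref{I}.
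\end{proof}

\section{Continuity of the solutions}

By \cite[Theorem 3.17]{Bou} there are a K\"ahler form $\omega_X$ and a function $\psi\le0$, with analytic singularities exactly along $\Sigma$, such that $\omega+dd^c\psi\ge\omega_X$. Let $d$ be the distance of $\omega_X$. If $\Sigma\ne\emptyset$, the {\L}ojasiewicz inequality gives
\begin{equation}\label{loj}
\psi\ge C\log d(\cdot,\Sigma)-C .
\end{equation}
For a bounded $\varphi\in\cP_\omega$ we set $M_\delta(x)=\sup\{\varphi(y):d(x,y)\le\delta\}$. Part (A) of the next lemma is the regularization of B{\l}ocki and Ko{\l}odziej \cite{BK}, with its errors made explicit.

\begin{lemma}\label{reg}
{\bf (A)} There is $C>0$ such that for small $\delta$, with $\eps=C/|\log\delta|$, some $\varphi_\delta\in\cP_{\omega+\eps\omega_X}$ satisfies $|\varphi_\delta-M_\delta|\le\eps$.

\smallskip\noindent
{\bf (B)} For $K>1$ and small $r$ we have
\[
M_{r^K}\ge(2K-1)M_r-(2K-2)M_{\sqrt r}-C_K/|\log r| .
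\]
\end{lemma}

\begin{proof}
Choose finitely many concentric coordinate balls $B_i'\Subset B_i\Subset B_i''$ such that the $B'_i$ cover $X$, and write $\omega=dd^c\rho_i$ on $B_i''$. Let $u_i^\delta(x)$ be the supremum of $\rho_i+\varphi$ over the closed euclidean ball of center $x$ and radius $\delta$. It is psh in $x$, and it is a bounded convex nondecreasing function of $\log\delta$. Multiplying $\delta$ by a fixed constant therefore changes it by $O(1/|\log\delta|)$. Hence
\[
|u_i^\delta-\rho_i-M_\delta|\le C_1/|\log\delta|\quad\text{on }\overline{B_i}.
\]
Statement (B) now follows from the convexity in $\log\delta$. For (A), take smooth functions $\beta_i\le0$ equal to $0$ on $B_i'$ and to $-1$ near $\partial B_i$, and set
\[
\varphi_\delta(x)=\max_{i\,:\,x\in B_i}\big(u_i^\delta-\rho_i+3C_1\beta_i/|\log\delta|\big)(x).
\]
Near $\partial B_i$ the $i$-th term is smaller than another one, so $\varphi_\delta$ has the required properties.
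\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (B) and (C)]
Let $\varphi$ be the solution. The functions $v_\delta=(1-\eps)\varphi_\delta+\eps\psi$ are $\omega$-psh, are at most $1$, and converge to $\varphi$ pointwise outside $\Sigma$. By dominated convergence and Lemma \ref{stab} (B), $v_\delta\le\varphi+o(1)$ uniformly. Thus
\begin{equation}\label{low}
\varphi\ge M_\delta+\frac{C\psi}{|\log\delta|}-\eta(\delta),\qquad \lim_{\delta\to0}\eta(\delta)=0 .
\end{equation}
Since $\varphi$ is upper semicontinuous, only lower semicontinuity is in question. At a point $x_0\notin\Sigma$ it follows from \eqref{low}, because $\psi$ is bounded near $x_0$ and $M_\delta(x)\ge\varphi(x_0)$ when $d(x,x_0)\le\delta$.

Now suppose that $x_0\in\Sigma$ and that $\varphi|_\Sigma$ is continuous at $x_0$. Let $x\to x_0$ with $x\notin\Sigma$, and put $r=d(x,\Sigma)$. The closed ball of center $x$ and radius $r$ meets $\Sigma$, so $\liminf M_r(x)\ge\varphi(x_0)$. Upper semicontinuity gives $\limsup M_{\sqrt r}(x)\le\varphi(x_0)$. By Lemma \ref{reg} (B), $\liminf M_{r^K}(x)\ge\varphi(x_0)$ for every fixed $K$. We apply \eqref{low} with $\delta=r^K$ and use \eqref{loj} to get
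\[
\liminf\varphi(x)\ge\varphi(x_0)-C/K,
\]
where $C$ does not depend on $K$. Letting $K\to\infty$ proves the continuity at $x_0$. The last assertion of (B) holds because an upper semicontinuous function on $\Sigma$ is continuous outside a meagre set.

By the theorem of Collins and Tosatti \cite{CT}, $\Sigma$ is the union of the irreducible subvarieties $V$ of positive dimension with $\int_V\omega^{\dim V}=0$. If $\dim\Sigma\le1$, it is thus a finite union of curves on which $\omega$ vanishes. On the normalization of each curve $\varphi$ is subharmonic, hence constant. So $\varphi|_\Sigma$ is locally constant, and (C) follows from (B).
\end{proof}

\section{A gluing lemma for semipositive forms}\label{sglue}

Let $Y=(\PP^1)^N$ and let $\theta\ge0$ be the curvature form of a smooth hermitian line bundle $L$ on $Y$. On $Y\times Y$ we write $\theta_i=\pr_i^*\theta$ and $L_i=\pr_i^*L$. Let $R=\bigcup_eR_e$ be a finite union of connected and simply connected compact complex submanifolds of $Y\times Y$, one of which is the diagonal. We assume that $\pr_1$ is injective on each $R_e$ and that $\theta_1|_{R_e}=\theta_2|_{R_e}$.

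\begin{definition}
A bounded function $U$ on $Y\times(-\infty,0)$ is \emph{admissible} if
\begin{itemize}
\item[\rm(U1)] $U(y,\log|\zeta|)$ is $\theta$-psh on $Y\times\{0<|\zeta|<1\}$;
\item[\rm(U2)] $|U(y,\tau)-U(y',\tau)|\le Ce^{-\tau}d(y,y')$ for all $y,y',\tau$, where $d$ is a Riemannian distance;
\item[\rm(U3)] $U(y,2\tau)\le U(y',\tau)$ and $U(y',2\tau)\le U(y,\tau)$ whenever $(y,y')\in R$.
\end{itemize}
\end{definition}

Such a function is convex and nondecreasing in $\tau$. Its limit $U(\cdot,-\infty)$ takes equal values at $y$ and $y'$ when $(y,y')\in R$, but it need not be continuous.

\begin{lemma}\label{glue}
Let $\Lambda\subset Y$ be an algebraic subset of dimension $p$. There exist a projective manifold $X$ of dimension $p+2$, a smooth closed big form $\omega\ge0$ with integral class, an algebraic subset $E\subset X$ and a surjective morphism $\sigma:E\to\Lambda$ with the following properties.

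\smallskip\noindent
{\bf (A)} Every bounded $\varphi\in\cP_\omega$ satisfies $\varphi|_E=\varphi^\flat\circ\sigma$ for a function $\varphi^\flat$ on $\Lambda$. This function is $\theta$-subharmonic on every smooth compact curve contained in $\Lambda$, and $\varphi^\flat(y)=\varphi^\flat(y')$ for $(y,y')\in R\cap\Lambda^2$. It is continuous if $\varphi$ is.

\smallskip\noindent
{\bf (B)} For every admissible $U$ there is a bounded $\psi\in\cP_\omega$ with $\psi^\flat=U(\cdot,-\infty)|_\Lambda$.
\end{lemma}

\begin{proof}
Pull-backs are omitted from the notation.

\medskip\noindent
{\bf (I) Chains of rational curves.}
The bundle $L_1\otimes L_2^{-1}$ is flat on $R_e$, so there is a holomorphic isometry $\iota_e:L_1^{-1}\to L_2^{-1}$ over $R_e$. On $R_e\cap R_{e'}$ the quotient $\iota_e/\iota_{e'}$ is holomorphic of modulus one, hence takes finitely many values. After multiplying the $\iota_e$ by generic constants of modulus one, the lines spanned by the vectors $(\xi,\iota_e\xi)$ therefore form pairwise disjoint submanifolds $\widetilde R_e\simeq R_e$ of the bundle $J$ of lines in $L_1^{-1}\oplus L_2^{-1}$.

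Let $(a,b)$ be coordinates on $T=\PP^1\times\PP^1$ and let $\Gamma=(\PP^1\times\{0\})\cup(\{0\}\times\PP^1)$. Over $Y\times Y\times T$ consider the vector bundle
\[
\mathcal F=L_1^{-1}(\{b=\infty\})\oplus L_2^{-1}(\{a=\infty\}).
\]
Let $M$ be its bundle of lines, with tautological line bundle $\mathcal L^{-1}\subset\mathcal F$. Fix a smooth metric on $\mathcal L$, with curvature $\gamma$. A vector $x\in\mathcal L^{-1}$ has a component $x_1\in L_1^{-1}$ if $b\ne\infty$, and a component $x_2\in L_2^{-1}$ if $a\ne\infty$. Let $M_i\subset M$ be the open set where $x_i$ is defined and nonzero for $x\ne0$. The function $g_i=\log(|x_i|^2/|x|^2)$ is smooth on $M_i$, and
\[
\gamma+dd^cg_i=\theta_i .
\]

The natural map $L_1^{-1}\oplus L_2^{-1}\to\mathcal F$ vanishes on the first summand exactly where $b=\infty$, and on the second exactly where $a=\infty$. Since $(\infty,\infty)\notin\Gamma$, the images of the vectors $(\xi,\iota_e\xi)$ define a subvariety $Z^e\simeq R_e\times\Gamma$ of $M$. Let $Y_1\simeq Y\times Y$ be the set of first summands over $(a,b)=(\infty,0)$, and $Y_2$ the set of second summands over $(0,\infty)$. Put $Z=Y_1\cup Y_2\cup\bigcup_eZ^e$. By construction:
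\begin{itemize}
\item $Z\cap\{b\ne\infty\}\subset M_1$ and $Z\cap\{a\ne\infty\}\subset M_2$;
\item $Z^e$ lies in $Y_1$ over $(\infty,0)$ and in $Y_2$ over $(0,\infty)$;
\item over $\C^2\subset T$ we have $M=J\times\C^2$ and $Z=\bigsqcup_e\widetilde R_e\times\{ab=0\}$, and $g:=g_1-g_2$ vanishes on this set.
\end{itemize}

\medskip\noindent
{\bf (II) The manifold $X$.}
The set $R'=R\cap\Lambda^2$ has dimension at most $p$. Fix $o\in Y$. For $y'\in Y$ let $C(y')$ be the chain of $N$ coordinate lines which joins $y'$ to $o$ by changing the coordinates in order. Put
\[
K_1=\bigcup_{(y,y')\in R'}\{y\}\times C(y')\subset Y_1,\qquad K_2=\bigcup_{(y,y')\in R'}C(y)\times\{y'\}\subset Y_2 .
\]
Let $Z'\subset Z$ be the union of $K_1$, $K_2$ and of the parts of the $Z^e$ which lie over $R'$. It is algebraic of dimension at most $p+1$. Set $Z_1'=Z'\cap\{b=0\}$ and $Z_2'=Z'\cap\{a=0\}$. The maps $\pr_i:Z_i'\to\Lambda$ are surjective with connected fibres.

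Let $M'\subset M$ be a complete intersection of dimension $p+2$, cut out by general sufficiently ample hypersurfaces containing $Z'$. It is connected and Cohen-Macaulay. It is smooth outside $Z'$ by Bertini's theorem, and also at a general point of each $(p+1)$-dimensional component of $Z'$. Hence it is normal. Let $\widetilde M\to M'$ be a projective resolution such that the preimage of $Z'$ is a reduced normal crossing divisor $D=\{s=0\}$. The fibres of $D\to Z'$ are connected, by Zariski's main theorem.

Choose a hermitian ample bundle $A$ on $\widetilde M$, with K\"ahler curvature form $\alpha$. We take it so positive that $\mathcal O(D)\otimes A^2$ is very ample and
\begin{equation}\label{pos}
\gamma+\alpha>0,\qquad\alpha\ge4\,dd^c\log(1+|a|^2)+4\,dd^c\log(1+|b|^2).
\end{equation}
Let $h$ be a general section of $\mathcal O(D)\otimes A^2$. Its divisor is smooth and transverse to the regular part of $D$. In the $\PP^1$-bundle compactifying $A^{-1}$, with fibre coordinate $v=v_1/v_0$, consider the hypersurface
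\[
X'=\{s\,v_0^2=h\,v_1^2\}.
\]
By the Jacobian criterion it is singular only where $v=0$ and $s=ds=0$. This set has codimension at least two, so $X'$ is normal. Each component of $X'$ dominates $\widetilde M$, and the fibre over a general point of $D$ is a single point. Thus $X'$ is connected.

Let $X\to X'$ be a projective resolution and put $\rho=|v|^2:X\to[0,+\infty]$. We record three facts.
\begin{itemize}
\item The map $\{\rho=0\}\to Z'$ is surjective with connected fibres, and $\{\rho<\rho_0\}$ maps into any given neighbourhood of $Z'$ when $\rho_0$ is small.
\item A local holomorphic function on $M$ which vanishes on $Z$ is divisible by $s$ on $\widetilde M$, and $s=hv^2$ on $\{\rho<+\infty\}$. In particular such a function is $O(\rho)$.
\item We have $dd^c\log\rho=\alpha$ on $\{0<\rho<+\infty\}$. With $\nabla$ the Chern connection,
\begin{equation}\label{ddrho}
dd^c\rho=\tfrac i{2\pi}\nabla v\wedge\overline{\nabla v}+\rho\,\alpha\quad\text{on }\{\rho<+\infty\}.
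\end{equation}
\end{itemize}

\medskip\noindent
{\bf (III) The form $\omega$.}
Let $0\le\beta(a)\le1$ be smooth, equal to $0$ for $|a|\le1/2$ and to $1$ for $|a|\ge1$. The function $G=\beta g_1+(1-\beta)g_2$ is smooth near $Z$, it equals $g_i$ on $Z_i'$, and
\begin{equation}\label{err}
\gamma+dd^cG=\beta\theta_1+(1-\beta)\theta_2+\big(g\,dd^c\beta+d\beta\wedge d^cg+dg\wedge d^c\beta\big).
\end{equation}
Over $1/2\le|a|\le1$ the set $Z$ is a complex submanifold on which $g$ vanishes. So locally $g=\operatorname{Re}\sum B_if_i$, with $B_i$ smooth and $f_i$ holomorphic and zero on $Z$. On $X$ this reads $g=\operatorname{Re}(Bv^2)$, where $B$ is a local smooth function on $\widetilde M$. For tangent vectors $\xi$ we deduce
\[
|g|\le C\rho,\qquad|\partial g(\xi)|\le C\big(\rho^{1/2}|\nabla_\xi v|+\rho|\xi|_\alpha\big),\qquad|\partial\beta(\xi)|\le C|\xi|_\alpha .
\]
By \eqref{ddrho} and the Cauchy-Schwarz inequality, the bracket in \eqref{err} is at least $-K\,dd^c\rho$ for some constant $K$. Thus $G+K\rho$ is smooth and $\gamma$-psh on a neighbourhood of $\{\rho\le\rho_0\}$, for small $\rho_0$.

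Take $C_0$ so large that $\log\rho+C_0>G+K\rho+1$ on $\{\rho_0/2\le\rho\le\rho_0\}$. Let $w$ be a regularized maximum of $G+K\rho$ and $\log\rho+C_0$ on $\{\rho<\rho_0\}$, extended by $\log\rho+C_0$ elsewhere. We define
\[
\omega=\gamma+dd^cw\ \text{ on }\{\rho<+\infty\},\qquad\omega=\gamma+\alpha\ \text{ on }\{\rho>\rho_0\}.
\]
This is a smooth closed semipositive form on $X$, in the integral class $c_1(\mathcal L)+\{v=\infty\}$. It is big by \eqref{pos}, since $X\to\widetilde M$ is generically finite. Near $\{\rho=0\}$ we have $w=G+K\rho$.

\medskip\noindent
{\bf (IV) Proof of (A).}
Let $E_i\subset\{\rho=0\}$ be the preimage of $Z_i'$ and let $\sigma_i:E_i\to\Lambda$ be induced by $\pr_i$. We take $E=E_1$ and $\sigma=\sigma_1$. On $E_i$ we have $w=g_i$. So $\omega$ and $\sigma_i^*\theta$ have the same pull-back to any manifold mapping into $E_i$.

The fibres of $\sigma_i$ are compact and connected. A bounded $\varphi\in\cP_\omega$ is psh on a resolution of each of their components, so it is constant on each fibre. We write $\varphi|_{E_i}=\varphi_i\circ\sigma_i$. If $(y,y')\in R_e\cap\Lambda^2$, the point of $Z^e$ over $(y,y',0,0)$ belongs to $Z_1'\cap Z_2'$. Therefore $\varphi_1(y)=\varphi_2(y')$. The diagonal gives $\varphi_1=\varphi_2=:\varphi^\flat$, and the invariance follows.

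Let $C\subset\Lambda$ be a smooth compact curve. Normalizing a curve of $E$ which dominates $C$, we get a finite map $\nu:\widetilde C\to C$ such that $\varphi^\flat\circ\nu$ is $\nu^*\theta$-subharmonic. So $\varphi^\flat|_C$ is $\theta$-subharmonic outside the branch values. Its $\theta$-subharmonic extension pulls back to $\varphi^\flat\circ\nu$, hence equals $\varphi^\flat|_C$. Finally $\sigma$ is a continuous surjection of compact spaces, so $\varphi^\flat$ is continuous when $\varphi$ is.

\medskip\noindent
{\bf (V) Proof of (B).}
Denote by $(y_1,y_2)$ the map $X\to Y\times Y$. By \eqref{pos}, the functions
\[
\tau_1=\tfrac14\log\rho+\log\frac{|a|^2}{1+|a|^2},\qquad\tau_2=\tfrac14\log\rho+\log\frac{|b|^2}{1+|b|^2}
\]
are psh and negative on $\{\rho<1\}$. For small $\rho_1$, the set $\{\rho<\rho_1\}$ is the union of
\[
V_1=\{\rho<\rho_1,\ |b|<1\}\quad\text{and}\quad V_2=\{\rho<\rho_1,\ |a|<1\},
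\]
and $V_i$ maps into a compact subset of $M_i$. On $V_i$ we set
\[
\Psi_i=g_i+U(y_i,\tau_i)+e^{\tau_i}.
\]
By (U1) and monotonicity in $\tau$, substituting a psh function for $\tau$ in $U$ gives a $\theta$-psh function. (For smooth data this is the chain rule, and the general case follows by decreasing limits.) Thus $\Psi_i$ is bounded and $\gamma$-psh. By (U3), $\Psi_1=\Psi_2$ on $V_1\cap V_2\cap\{\rho=0\}$.

We claim that $\Psi_1\le\Psi_2$ on $V_1\cap\{|b|>1/2\}$ if $\rho_1$ is small. Over $1/2\le|b|\le1$ the set $Z$ is smooth, so a point with $\rho>0$ maps to within distance $C\rho$ of $Z$. Hence $|a|\le C\rho$, $|g|\le C\rho$, and $(y_1,y_2)$ is within distance $C\rho$ of some $(y,y')\in R$. Moreover
\[
\tau_2=\tfrac14\log\rho+O(1),\qquad\tau_1\le\tfrac94\log\rho+C\le2\tau_2 .
\]
Since $e^{-2\tau_2}\rho=O(\rho^{1/2})$, properties (U2) and (U3) give
\begin{align*}
U(y_1,\tau_1)&\le U(y_1,2\tau_2)\le U(y,2\tau_2)+C\rho^{1/2}\\
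&\le U(y',\tau_2)+C\rho^{1/2}\le U(y_2,\tau_2)+C'\rho^{1/2}.
\end{align*}
On the other hand $e^{\tau_2}-e^{\tau_1}\ge C^{-1}\rho^{1/4}$, which absorbs the errors and proves the claim. Symmetrically, $\Psi_2\le\Psi_1$ on $V_2\cap\{|a|>1/2\}$.

It follows that $\Psi(x)=\max\{\Psi_i(x):x\in V_i\}$ is bounded and $\gamma$-psh on $\{\rho<\rho_1\}$. For large $C_1$, the function $\max(\Psi,\log\rho+C_1)$ equals $\log\rho+C_1$ where $\rho\ge\rho_1/2$. We extend it by this formula and subtract $w$. The result $\psi$ is constant for large $\rho$, and it is a bounded $\omega$-psh function on $X$. On $E$ we have $\Psi=g_1+U(y_1,-\infty)$ and $w=g_1$. So $\psi^\flat=U(\cdot,-\infty)$ on $\Lambda$.
\end{proof}

\section{Existence of discontinuous solutions}\label{sex}

{\bf The data.}
We apply Lemma \ref{glue} to $Y=(\PP^1)^6$, with coordinates $(s,t,z_1,z_2,\zeta_1,\zeta_2)$. We write $q=(s,t)$ and
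\[
F_1(s,t)=(s,t+1),\qquad F_2(s,t)=(t,0).
\]
These are holomorphic self-maps of $\PP^1\times\PP^1$. Let $\eta(z)=dd^c\log(1+|z|^2)$ and $\theta_0=\eta(s)+\eta(t)$.

Let $\lambda(z)$ be a regularized maximum of $0$ and $\log|z|^2-1$ which vanishes near $\{|z|\le1\}$. The form $\kappa=dd^c\lambda\ge0$ extends smoothly to $\PP^1$ and has mass one. The function $h=\log|z|^2-\lambda$ is $\kappa$-subharmonic on $\PP^1$, with $h\le1$, $h(1)=0$ and $h(0)=-\infty$. We set
\[
g(s,z)=\log\Big(1+\frac{e^{h(z)}}{1+|s|^2}\Big),\qquad c(s)=g(s,1)=\log\frac{2+|s|^2}{1+|s|^2},
\]
\[
\theta=\theta_0+\kappa(z_1)+\kappa(z_2)+\eta(\zeta_1)+\eta(\zeta_2)+dd^cg(s,z_1).
\]
The function $g$ is smooth on $\PP^1\times\PP^1$, so $\theta$ is smooth with integral class. It is semipositive because
\[
\eta(s)+\kappa(z_1)+dd^cg=dd^c\log\big((1+|s|^2)e^{\lambda(z_1)}+|z_1|^2\big)
\]
on $\C^2$. We also note that $g(s,0)=0$ and
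\begin{equation}\label{c}
\frac1{2+|s|^2}\le c(s)\le\frac1{1+|s|^2},\qquad\eta(s)+dd^cc=\eta(s/\sqrt2)\ge\tfrac12\eta(s).
\end{equation}

The set $R$ is the union of the following submanifolds.
\begin{enumerate}
\item The diagonal.
\item The graphs of six automorphisms of $Y$ preserving $\theta$, each acting on one coordinate. They are an irrational rotation of $z_1$, an irrational rotation of $z_2$, and for each $\zeta_i$ two irrational rotations of the sphere about different axes.
\item The two surfaces $\{(P_e(q),Q_e(q)):q\in\PP^1\times\PP^1\}$, $e=1,2$, where
\begin{align*}
P_1(q)&=(s,t,0,1,s/\sqrt2,t+1),&Q_1(q)&=(s,t+1,1,1,s,t),\\
P_2(q)&=(s,t,1,0,t/\sqrt2,0),&Q_2(q)&=(t,0,1,1,s/\sqrt2,t).
\end{align*}
\end{enumerate}
The coordinates $\zeta_i$ are chosen so that the forms match. Indeed \eqref{c} gives
\begin{align*}
P_1^*\theta=Q_1^*\theta&=\eta(s)+\eta(s/\sqrt2)+\eta(t)+\eta(t+1),\\
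P_2^*\theta=Q_2^*\theta&=\eta(s/\sqrt2)+\eta(t)+\eta(t/\sqrt2).
\end{align*}
So the hypotheses of Section \ref{sglue} are satisfied.

The set $\Lambda$ is the union, over all $q\in\PP^1\times\PP^1$, of ten coordinate lines. The first two are the $z_1$-line and the $z_2$-line through $(q,1,1,0,0)$. For each of the four points $P_e(q)$, $Q_e(q)$, we add the $\zeta_1$-line through it and the $\zeta_2$-line through the point of that line where $\zeta_1=0$. Thus $\Lambda$ is algebraic of dimension $3$, and Lemma \ref{glue} provides $(X,\omega)$ with $\dim X=5$. For bounded $\varphi\in\cP_\omega$ we put
\[
\widehat\varphi(q)=\varphi^\flat(q,1,1,0,0).
\]

\begin{lemma}\label{chain}
Every bounded $\varphi\in\cP_\omega$ satisfies
\[
\widehat\varphi(s,t+1)\le\widehat\varphi(s,t)+c(s),\qquad\widehat\varphi(t,0)\le\widehat\varphi(s,t).
\]
If $\varphi$ is continuous, then $\widehat\varphi(\infty,0)\le\widehat\varphi(j,0)+4/j$ for every integer $j\ge1$.
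\end{lemma}

\begin{proof}
On each of the ten lines, $\varphi^\flat$ is $\theta$-subharmonic and invariant under the corresponding rotations. The group of rotations fixing a quasi-subharmonic function is closed, because rotations act continuously on $L^1$. So $\varphi^\flat$ is radial on the $z_i$-lines. On the $\zeta_i$-lines it is invariant under $SO(3)$, hence constant. The equalities $\varphi^\flat\circ P_e=\varphi^\flat\circ Q_e$ thus become
\[
\varphi^\flat(q,0,1,0,0)=\widehat\varphi(F_1q),\qquad\varphi^\flat(q,1,0,0,0)=\widehat\varphi(F_2q).
\]
Now $\kappa$ vanishes near the closed unit disc. There $\varphi^\flat+g(s,\cdot)$ is radial and subharmonic on the $z_1$-line, and so is $\varphi^\flat$ on the $z_2$-line. Their values at $0$ do not exceed their values at $1$. This gives the two inequalities. By \eqref{c},
\[
\widehat\varphi(2j,0)\le\widehat\varphi(j,2j)\le\widehat\varphi(j,0)+2j\,c(j)\le\widehat\varphi(j,0)+2/j .
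\]
Hence $\widehat\varphi(2^mj,0)\le\widehat\varphi(j,0)+4/j$ for all $m$. If $\varphi$ is continuous we may let $m\to\infty$.
\end{proof}

\begin{lemma}\label{wells}
There are $\eps>0$ and a bounded $\psi\in\cP_\omega$ such that $\widehat\psi(\infty,0)=0$ and $\widehat\psi(j,0)=-\eps$ for all integers $j\ge0$.
\end{lemma}

\begin{proof}
{\bf (I) The wells.}
Define $\ell(z)=\log(9|z|^2)+1-9|z|^2$ for $|z|\le1/3$, and $\ell=0$ elsewhere on $\PP^1$. Then $\ell\le0$, $\ell$ is $C^1$ outside the origin, and $dd^c\ell\ge-9\,dd^c|z|^2$ on $\C$. For integers $j\ge0$ and $0\le k\le j^2$, and for $\tau<0$, set
\[
u_{j,k}(s,t,\tau)=\max\Big\{2^{-\sqrt j}\,\ell(s-j),\ \ 2^{-j}\,\ell(t-k),\ \ 2^{-j-k}\,\tau,\ \ \frac k{1+j^2}-1\Big\}.
\]
This function takes values in $[-1,0]$ and vanishes outside the bidisc
\[
D_{j,k}=\{|s-j|\le1/3,\ |t-k|\le1/3\}.
\]
These bidiscs are disjoint. For a small $\eps\in(0,1)$ we put $u=\eps\sum_{j,k}u_{j,k}$, so that $-\eps\le u\le0$. We prove the following properties.
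\begin{itemize}
\item[(a)] $u(q,\log|\zeta|)$ and $u(F_eq,\log|\zeta|)$ are $\frac12\theta_0$-psh for $0<|\zeta|<1$.
\item[(b)] $u(\cdot,\tau)$ is Lipschitz with constant $Ce^{-\tau/2}$.
\item[(c)] $u(F_1q,2\tau)\le u(q,\tau)+c(s)$.
\item[(d)] $u(F_2q,\tau)\le u(q,\tau)$.
\end{itemize}

On $D_{j,k}$ the euclidean K\"ahler form is at most $C(1+j)^8\theta_0$. So $u_{j,k}$ is $C(1+j)^82^{-\sqrt j}\theta_0$-psh, and these constants are summable over all $(j,k)$. Thus $u$ is a decreasing limit of $C\eps\,\theta_0$-psh functions. As $F_e^*\theta_0\le C\theta_0$, (a) holds for small $\eps$.

Since $2^{-\sqrt j}\ge2^{-j}\ge2^{-j-k}$, we may replace $\ell$ by $\max(\ell,\tau)$ in the definition of $u_{j,k}$. The euclidean gradient of $\max(\ell,\tau)$ is bounded by $Ce^{-\tau/2}$. So $u_{j,k}$ is Lipschitz for $\theta_0$ with constant $C(1+j)^42^{-\sqrt j}e^{-\tau/2}$. Summing gives (b).

Properties (c) and (d) are trivial outside the bidiscs, so let $q\in D_{j,k}$. By \eqref{c} we have $\eps/(1+j^2)\le c(s)$ when $\eps$ is small, uniformly in $j$. If $k<j^2$, then $F_1q\in D_{j,k+1}$ and
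\[
u_{j,k+1}(s,t+1,2\tau)\le u_{j,k}(s,t,\tau)+\frac1{1+j^2}.
\]
If $k=j^2$, then $u(q,\tau)\ge-\eps/(1+j^2)$ while $u(F_1q,2\tau)\le0$. This proves (c). Finally $F_2q\in D_{k,0}$, and since $\sqrt k\le j$,
\[
u_{k,0}(t,0,\tau)=\max\big\{2^{-\sqrt k}\ell(t-k),\ 2^{-k}\tau,\ -1\big\}\le u_{j,k}(s,t,\tau).
\]
This proves (d).

\medskip\noindent
{\bf (II) The admissible function.}
We define a bounded function $U$, independent of $\zeta_1,\zeta_2$, by
\begin{multline*}
U(q,z_1,z_2,\tau)+g(s,z_1)=\max\big\{u(q,\tau)+c(s)+h(z_1)+h(z_2),\\
u(F_1q,\tau)+h(z_2),\ \ u(F_2q,\tau)+c(s)+h(z_1),\ \ -1\big\}.
\end{multline*}
By (a) and \eqref{c}, each entry of the maximum is $(\theta_0+\kappa(z_1)+\kappa(z_2))$-psh. This gives (U1). Replacing $h$ by the Lipschitz function $\max(h,-4)$ does not change the maximum, so (b) gives (U2).

The function $U$ is nondecreasing in $\tau$ and invariant under the six rotations. So (U3) holds on the diagonal and on the six graphs. Next,
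\[
U(q,0,1,\tau)=u(F_1q,\tau),\qquad U(q,1,0,\tau)=u(F_2q,\tau),
\]
\[
U(q,1,1,\tau)=\max\{u(q,\tau),\ u(F_1q,\tau)-c(s),\ u(F_2q,\tau)\}.
\]
By (c) and (d),
\begin{equation}\label{sand}
U(q,1,1,2\tau)\le u(q,\tau)\le U(q,1,1,\tau).
\end{equation}
We have $U(P_eq,\tau)=u(F_eq,\tau)$ and $U(Q_eq,\tau)=U(F_eq,1,1,\tau)$. Hence \eqref{sand}, applied at $F_eq$, gives (U3) on the two remaining surfaces.

Thus $U$ is admissible. By Lemma \ref{glue} (B) and \eqref{sand} there is a bounded $\psi\in\cP_\omega$ with $\widehat\psi=u(\cdot,-\infty)$. This function equals $-\eps$ at $(j,0)$ and $0$ at $(\infty,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Let first $n=5$. Fix an integer $j>8/\eps$ and choose points $x_j,x_\infty\in E$ above $(j,0,1,1,0,0)$ and $(\infty,0,1,1,0,0)$. By Lemma \ref{chain},
\begin{equation}\label{gap}
\varphi(x_\infty)-\varphi(x_j)\le\eps/2\quad\text{for every continuous }\varphi\in\cP_\omega .
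\end{equation}
This inequality passes to pointwise limits, and the function $\psi$ of Lemma \ref{wells} violates it. This proves (B).

Since $\psi$ is upper semicontinuous, there is a smooth function $H\ge\psi$ with $H(x_j)<-3\eps/4$. The envelope $\varphi_0=\sup\{u\in\cP_\omega:u\le H\}$ is $\omega$-psh and satisfies $\psi\le\varphi_0\le H$. So
\[
\varphi_0(x_\infty)-\varphi_0(x_j)>3\eps/4,
\]
and $\varphi_0$ is discontinuous. This proves (C).

By \cite{Ber} (see also \cite{DT}), the envelope of a smooth function satisfies
\[
(\omega+dd^c\varphi_0)^n\le\mathbf 1_{\{\varphi_0=H\}}(\omega+dd^cH)^n .
\]
So this measure has a bounded density $f_0$. Approximate $f_0$ in $L^1$ by uniformly bounded smooth densities $f_i>0$ of the same mass. By Corollary \ref{conv} the solutions $\varphi_i$ of \eqref{MA} converge uniformly to $\varphi_0-\sup_X\varphi_0$. For large $i$ they violate \eqref{gap}, which proves (A).

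For $n>5$ we take $X\times\PP^{n-5}$ with the form $\omega+\omega_{FS}$ and the product volume form. The solution and the envelope are the pull-backs of the previous ones. Statement (B) follows by restriction to a slice $X\times\{\mathrm{pt}\}$.
\end{proof}

\section{Appendix: relation with earlier works}

Lemma \ref{stab} uses Ko{\l}odziej's capacity method \cite{Kol} and the stability argument of \cite{EGZ1}. The iteration with an arbitrary integrable $F$ is that of Benelkourchi, Guedj and Zeriahi \cite{BGZ}. Theorem \ref{main} (A) only adds the identification of the resulting condition on $f$, its comparison with the Orlicz scale, and its necessity for radial densities. Ko{\l}odziej's condition asks that $\int_Xf\,w(\log(1+f))\,\Omega<+\infty$ for an increasing $w$ with $\int^\infty w^{-1/n}<+\infty$. It gives $m_f\le C/w$, so it implies \eqref{I}.

The difficulty of the continuity problem is already discussed in Appendix C of \cite{DP}. Global continuity for semipositive big forms was asserted in \cite{EGZ2}, but the comparison principle on which it relied was restricted to the ample locus in the erratum to that paper. Guedj, Lu and Zeriahi \cite{GLZ} proved that continuity of the solutions, continuity of envelopes and the continuous approximation property of \cite{EGZ1} are equivalent. The end of our proof of Theorem \ref{counter} follows their argument. The most general positive result we know is due to Cho and Choi \cite{CC}, who treat locally irreducible compact K\"ahler spaces and record the case of a general semipositive form as unknown. Theorem \ref{main} (B) and (C) need no contraction of $\Sigma$. Theorem \ref{counter} does not bear on the H\"older continuity of potentials on normal K\"ahler spaces, since its class cannot come from a K\"ahler form on such a space, by \cite{CC}.

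Two ingredients of the construction have classical models. Thin sequences of logarithmic poles occur in Forn{\ae}ss's example of a psh function without continuous decreasing approximations on a non-pseudoconvex domain \cite{FS}. Extending a semipositive metric from a neighbourhood of a subvariety by a regularized maximum is the device used by Koike \cite{Koi} for Zariski's example.

\begin{thebibliography}{BEGZ}
\small
\bibitem[BT]{BT} E. Bedford, B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982).
\bibitem[BGZ]{BGZ} S. Benelkourchi, V. Guedj, A. Zeriahi, \emph{A priori estimates for weak solutions of complex Monge-Amp\`ere equations}, arXiv:0704.0866.
\bibitem[Ber]{Ber} R. Berman, \emph{From Monge-Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit}, Math. Z. 291 (2019).
\bibitem[BK]{BK} Z. B{\l}ocki, S. Ko{\l}odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007).
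\bibitem[Bou]{Bou} S. Boucksom, \emph{Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).
\bibitem[BEGZ]{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Monge-Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).
\bibitem[CC]{CC} Y.-W. L. Cho, Y.-J. Choi, \emph{Continuity of solutions to complex Monge-Amp\`ere equations on compact K\"ahler spaces}, arXiv:2401.03935.
\bibitem[CT]{CT} T. Collins, V. Tosatti, \emph{K\"ahler currents and null loci}, Invent. Math. 202 (2015).
\bibitem[CGZ]{CGZ} D. Coman, V. Guedj, A. Zeriahi, \emph{Extension of plurisubharmonic functions with growth control}, J. Reine Angew. Math. 676 (2013).
\bibitem[DZZ]{DZZ} Q.-T. Dang, L. Zhang, B. Zhou, \emph{Uniform estimates for complex Monge-Amp\`ere equations: big cohomology classes}, arXiv:2608.19600.
\bibitem[DP]{DP} J.-P. Demailly, N. Pali, \emph{Degenerate complex Monge-Amp\`ere equations over compact K\"ahler manifolds}, Internat. J. Math. 21 (2010). Numbers refer to the expanded arXiv version.
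\bibitem[DT]{DT} E. Di Nezza, S. Trapani, \emph{Monge-Amp\`ere measures on contact sets}, Math. Res. Lett. 28 (2021).
\bibitem[DGZ]{DGZ} S. Dinew, V. Guedj, A. Zeriahi, \emph{Open problems in pluripotential theory}, arXiv:1511.00705.
\bibitem[DZ]{DZ} S. Dinew, Z. Zhang, \emph{On stability and continuity of bounded solutions of degenerate complex Monge-Amp\`ere equations over compact K\"ahler manifolds}, Adv. Math. 225 (2010).
\bibitem[EGZ1]{EGZ1} P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Singular K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009).
\bibitem[EGZ2]{EGZ2} P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Viscosity solutions to degenerate complex Monge-Amp\`ere equations}, Comm. Pure Appl. Math. 64 (2011); Erratum, ibid. 70 (2017).
\bibitem[FS]{FS} J. E. Forn{\ae}ss, B. Stens{\o}nes, \emph{Lectures on counterexamples in several complex variables}, Princeton University Press, 1987.
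\bibitem[GGZ]{GGZ} V. Guedj, H. Guenancia, A. Zeriahi, \emph{Continuity of singular K\"ahler-Einstein potentials}, arXiv:2012.02018.
\bibitem[GL]{GL} V. Guedj, C. H. Lu, \emph{Uniform estimates: from Yau to Ko{\l}odziej}, arXiv:2502.02313.
\bibitem[GLZ]{GLZ} V. Guedj, C. H. Lu, A. Zeriahi, \emph{Plurisubharmonic envelopes and supersolutions}, arXiv:1703.05254.
\bibitem[Koi]{Koi} T. Koike, \emph{On minimal singular metrics of certain class of line bundles whose section ring is not finitely generated}, Ann. Inst. Fourier 65 (2015).
\bibitem[Kol]{Kol} S. Ko{\l}odziej, \emph{The complex Monge-Amp\`ere equation}, Acta Math. 180 (1998).
\bibitem[Yau]{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation I}, Comm. Pure Appl. Math. 31 (1978).
\end{thebibliography}

\end{document}
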